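\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{nota}[thm]{Notation}
\newtheorem{rems}[thm]{Remarks}
\newtheorem{prob}[thm]{Problem}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\PH}{\mathbb{P}\mathcal{H}}
\newcommand{\tH}{\widetilde{\mathcal{H}}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cM}{\mathcal{M}}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\rank}{rank}

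\begin{document}

\title[A tame map theorem for strata]{A tame map theorem for strata of Abelian differentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Modulo homotheties, the balanced configuration spaces of the affine line are the hyperelliptic components of the projectivized strata of Abelian differentials. We extend the rigidity theory of these spaces to all components of all strata in genus $g\ge4$. A proper holomorphic map from a projectivized component to one of genus at most $g$ is the identity. The Jacobian is the only family of principally polarized Abelian varieties of dimension at most $g$ over a component that degenerates when a cylinder is pinched. In any dimension, a family with semistable degeneration contains a power of the Jacobian that accounts for all of the degeneration.

The fundamental groups of most strata are not known. The proofs rest on two new facts about these groups. The normal subgroup generated by the cylinder twists is generated by as many twists as the dimension of the stratum. A symplectic representation of degree at most $2g$ that is non-Abelian on this subgroup is the standard one, up to a sign.
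\end{abstract}

\maketitle

{\renewcommand{\thefootnote}{}\footnotetext{2020 \textit{Mathematics Subject Classification:} 32G15, 14H10, 30F30, 20F36.\\
\textit{Key words}: Abelian differential, stratum, automorphism group, configuration space, cylinder twist, period map.}}

\section{Introduction}

Let $g\ge2$, and let $\kappa=(m_1,\dots,m_n)$ be a partition of $2g-2$ into positive parts. The \emph{stratum} $\cH(\kappa)$ consists of the pairs $(X,\omega)$, where $X$ is a compact Riemann surface of genus $g$ and $\omega$ is a holomorphic $1$-form with zeros of orders $m_1,\dots,m_n$. It is a smooth quasi-projective orbifold of dimension $2g+n-1$. Throughout, $\cH$ is a connected component of a stratum, called a \emph{component of genus $g$}, and $\PH=\cH/\C^*$. Our subject is the holomorphic maps defined on $\cH$ and $\PH$, and in particular their automorphisms.

For two series of components this is a classical question. Let $\mathcal C^{r-1}_{\rm blc}$ be the space of $r$-point subsets $Q\subset\C$ with barycenter $0$, where $r=2g+1$ or $2g+2$. Assign to $Q$ the curve $y^2=\prod_{q\in Q}(x-q)$ with the form $dx/y$. This identifies $\mathcal C^{r-1}_{\rm blc}/\C^*$ with the projectivized hyperelliptic component of $\cH(2g-2)$ or of $\cH(g-1,g-1)$. By Lin's Tame Map Theorem, for $r>4$ a non-Abelian endomorphism of the configuration space preserves every orbit of the affine group. It follows that the biregular automorphisms of $\mathcal C^{r-1}_{\rm blc}$ are the homotheties; see Lin and Zaidenberg \cite{LZ}. These results depend on a detailed knowledge of the braid group. For a general component no presentation of the fundamental group is available.

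We need some conventions. All moduli spaces are regarded as orbifolds. A \emph{holomorphic map} is an equivariant holomorphic map of universal coverings, and we identify two maps that agree on points. We write $\cA_h$ for the moduli space of principally polarized Abelian varieties of dimension $h$. We let $\Gamma=\pi_1^{\rm orb}(\cH)$, and denote by
\[
\rho_0\colon\Gamma\to\Sp(2g,\Z)
\]
the \emph{standard representation}, given by the action on $H_1(X;\Z)$.

Suppose that the flat surface $(X,\omega)$ contains a cylinder. Stretching and shearing this cylinder gives a holomorphic map of a punctured disc to $\cH$, along which the core curve is pinched. We call it a \emph{pinching disc}. The loop around its puncture is a \emph{cylinder twist}. The cylinder twists generate a normal subgroup $N\subset\Gamma$, the \emph{twist subgroup}. By analogy with Lin's terminology, a homomorphism $\rho$ of $\Gamma$ is called \emph{Abelian} if $\rho(N)$ is an Abelian group.

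The main results on holomorphic maps are the following two theorems.

\begin{thm}\label{thm:tame}
Let $\cH$ and $\cH'$ be components of genera $g\ge4$ and $h$, where $2\le h\le g$. For a non-constant holomorphic map $F\colon\PH\to\PH'$ one of the following holds.

\textup{(i)} $\cH'=\cH$, and $F$ is the identity.

\textup{(ii)} $F$ extends holomorphically over the puncture of every pinching disc and over the cusps of every Teichm\"uller curve, and $\PH'$ contains a complete curve.
\end{thm}

\begin{cor}\label{cor:aut}
Let $\cH$ and $\cH'$ be as above.

\textup{(a)} A proper holomorphic map $\PH\to\PH'$ is the identity. In particular, $\PH$ has no non-trivial biholomorphic automorphism.

\textup{(b)} Every biholomorphic automorphism of $\cH$ is tame, that is, it preserves each $\C^*$-orbit.
\end{cor}

\begin{thm}\label{thm:abelian}
Let $\cH$ be a component of genus $g$, and let $f\colon\cH\to\cA_h$ be a holomorphic map.

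\textup{(a)} Suppose that $g\ge4$ and $h\le g$. Then either $h=g$ and $f$ is the period map $(X,\omega)\mapsto{\rm Jac}\,X$, or $f$ extends holomorphically over the puncture of every pinching disc.

\textup{(b)} Let $g\ge2$ and $h$ be arbitrary, and suppose that a cylinder twist has unipotent monodromy. Then over a finite unramified covering of $\cH$ the family $f$ is isogenous to $({\rm Jac}\,X)^k\times A_0$, where $k\ge0$ and $A_0$ has trivial monodromy along the pinching discs.
\end{thm}

Both theorems come from two results on the group $\Gamma$.

\begin{thm}\label{thm:rep}
Let $\cH$ be a component of genus $g\ge4$, and let $\rho\colon\Gamma\to\Sp(2h,\C)$ be a homomorphism, where $h\le g$. Then either all cylinder twists have the same image, or $h=g$ and $\rho$ is equivalent to $\chi\otimes\rho_0$ for a character $\chi\colon\Gamma\to\{\pm1\}$.
\end{thm}

\begin{thm}\label{thm:gen}
For every component $\cH$ of genus $g\ge2$, the group $N$ is generated by $2g+n-1$ cylinder twists. Any two cylinder twists are conjugate in $N$.
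\end{thm}

Theorem \ref{thm:system} gives the generators explicitly, along with the relations that we use.

Let us describe the earlier work. For configuration spaces and hyperelliptic loci, Lin's theorem was extended by Chen and Salter \cite{ChS} and by De Pool, Huxford, Minahan and Schillewaert \cite{DHMS}. For maps between hyperelliptic components their results are stronger than ours. Farb \cite{Fa} proved that the period map is the only non-constant holomorphic map $\cM_{g,m}\to\cA_h$ for $g\ge3$ and $h\le g$; see also \cite{Mo}. He starts from the classification of the representations of the mapping class group of degree at most $2g$, due to Franks and Handel \cite{FH} and Korkmaz \cite{Ko}. We follow the same order, from representations to holomorphic maps.

For strata, Calderon and Salter \cite{CS} determined the image of $\Gamma$ in the mapping class group for $g\ge5$, and found finite generating sets of Dehn twists for it; see also Hamenst\"adt \cite{Ha}. But $\Gamma$ can be much larger than this image \cite{Gi}, and a holomorphic map has no evident reason to respect the kernel. The group $\Gamma$ itself has been studied in genus $3$ \cite{LM}, in low codimension \cite{Sa}, and in connection with the Kontsevich--Zorich conjecture \cite{CHQY}. The use of Rauzy induction to produce Dehn twists goes back to Avila, Matheus and Yoccoz \cite{AMY} and Guti\'errez-Romo \cite{GR}. What is new here is that the twists and their relations are constructed in $\Gamma$ itself, for all components at once.

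\begin{rems}
(a) In Lin's theorem the Abelian maps are shown to be orbit-like. We do not prove the analogous statement: the second alternatives in Theorems \ref{thm:tame} and \ref{thm:abelian}(a) are not shown to force the map to be constant. This would follow if $N$ had finite index in $\Gamma$; see Problem \ref{prob}. No example of a non-constant map of this kind is known to us.

(b) If $\PH'$ contains no complete curve, then Theorem \ref{thm:tame} lists all holomorphic maps $\PH\to\PH'$. This is so when $\cH'$ is hyperelliptic, since $\PH'$ is then affine.

(c) The restriction $g\ge4$ comes from the exceptional representations of the braid groups on at most $6$ strands.
\end{rems}

The paper is organized as follows. In Section \ref{sec:twists} we attach an element of $\Gamma$ to every closed curve transverse to a direction on a flat surface, and establish the basic relations. Theorem \ref{thm:gen} is proved in Section \ref{sec:subgroup}, and Theorem \ref{thm:rep} in Section \ref{sec:reps}. Sections \ref{sec:abelian} and \ref{sec:strata} contain the proofs of Theorems \ref{thm:abelian} and \ref{thm:tame}, respectively.

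\section{Twists along monotone curves}\label{sec:twists}

\subsection{Flat forms}
Let $\tH$ be the universal covering of the orbifold $\cH$. It is a complex manifold on which $\Gamma$ acts. The action of $\C^*$ on $\cH$ lifts to an action of $\C$ on $\tH$ that commutes with $\Gamma$.

Let $x\in\tH$, and let $(S,\omega)$ be the corresponding translation surface, with set of zeros $Z$. Write $\omega=\xi+i\eta$, so that $\xi\wedge\eta>0$ on $S\setminus Z$. Let $\theta$ be a smooth closed complex $1$-form with compact support in $S\setminus Z$. If the area form of $\omega+\theta$ is still positive, we call $\omega+\theta$ a \emph{flat form}. It defines a translation structure on $S$ with the same zeros. Periods are local coordinates on $\tH$, and $H^1_c(S\setminus Z)=H^1(S,Z)$. Hence every point near $x$ is given by a flat form $\omega+\theta$ with $\theta$ small.

A path of flat forms that starts at $\omega$ determines a path in $\tH$ that starts at $x$. Suppose that it ends at $\tau^*\omega$, where $\tau$ is a diffeomorphism of $S$. Together with the isomorphism $\tau$ between its ends, the path is a loop in the orbifold $\cH$. So it defines an element $T\in\Gamma$. This element sends $x$ to the end point of the path, and identifies the surfaces over these two points by means of $\tau$.

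\subsection{The twist along a monotone curve}

\begin{defi}
A simple closed curve $\gamma\subset S\setminus Z$ is a \emph{transversal} to a given direction if it is nowhere tangent to that direction. It is \emph{monotone} if it is a transversal to some direction. Equivalently, the values of $\omega$ on its tangent vectors lie in an open half-plane. Corners that can be rounded off within this half-plane are allowed. Transversals to the vertical direction are oriented so that $\xi>0$ along them.
\end{defi}

Let $\gamma$ be monotone. After a rotation we may suppose that it is a transversal to the vertical direction. Put $a=\int_\gamma\xi>0$. Choose a thin annulus $A\subset S\setminus Z$ with coordinates $(s,y)\in(\R/a\Z)\times[-1,1]$ such that
\[
\gamma=\{y=0\},\qquad\xi=ds,\qquad ds\wedge dy>0 .
\]
Choose a smooth function $\Phi$ equal to $0$ for $y\le-1$ and to $1$ for $y\ge1$, with $\Phi'>0$ in between. Put
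\[
\nu=\Phi'(y)\,dy,\qquad\tau(s,y)=(s+a\Phi(y),y),
\]
and extend $\nu$ by zero and $\tau$ by the identity. Then $\tau$ is a Dehn twist, $\tau^*\nu=\nu$, and $\tau^*\xi=\xi+a\nu$. For large $K>0$ consider the broken line
\begin{equation}\label{eq:path}
\omega\ \longrightarrow\ \omega+iK\nu\ \longrightarrow\ \tau^*\omega+iK\nu\ \longrightarrow\ \tau^*\omega .
\end{equation}

All forms on this line are flat. For the first segment this holds because $\xi\wedge\nu\ge0$. The third segment is the pullback of the first one by $\tau$. On the second segment the area form is
\[
(\xi+ta\nu)\wedge\big((1-t)\eta+t\tau^*\eta\big)+K\,\xi\wedge\nu,\qquad 0\le t\le1 .
\]
The first term is positive outside $A$ and near $\partial A$, where $\tau$ is $C^1$-close to the identity. On the remaining compact part of $A$ the sum is positive once $K$ is large.

\begin{defi}
The \emph{twist} $T_\gamma=T_{x,\gamma}\in\Gamma$ is the element defined by \eqref{eq:path}.
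\end{defi}

The data used in the construction can be chosen to vary continuously in small families. Two choices for the same oriented curve can be joined by a path: the admissible rotations form an interval, and after shrinking $A$ the functions $y$ and $\Phi$ can be interpolated linearly. Rotating by $\pi$ and reversing $\gamma$ merely changes the sign of all forms in \eqref{eq:path}. Since $\Gamma$ is discrete, we obtain the following properties.

\begin{enumerate}
\item[(T1)] $T_{x,\gamma}$ depends only on $x$ and on the unoriented curve $\gamma$. It does not change when $(x,\gamma)$ varies continuously and $\gamma$ stays monotone.
\item[(T2)] $\varphi T_{x,\gamma}\varphi^{-1}=T_{\varphi x,\gamma}$ for all $\varphi\in\Gamma$.
\item[(T3)] $\rho_0(T_\gamma)$ is the transvection along $[\gamma]$.
\end{enumerate}

Suppose that $\gamma$ is the core curve of a horizontal cylinder. Take $A$ inside the cylinder, with $y$ proportional to the height. Then $\omega+w\nu$ is flat for all $w\in\C$ with ${\rm Im}\,w\ge0$, and $\tau^*(\omega+w\nu)=\omega+(w+a)\nu$. The periods are linear in $w$. So we get a holomorphic map to $\cH$ of the punctured disc with coordinate $e^{2\pi iw/a}$. This is the pinching disc, and $T_\gamma$ is the cylinder twist. The modulus of the cylinder tends to infinity at the puncture, so the disc leaves every compact subset of $\PH$.

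\subsection{Relations}
Let $\gamma$ and $\delta$ be transversals to the same direction that cross exactly once. The oriented smoothing of the crossing is again a transversal, which we denote by $\gamma+\delta$.

\begin{lem}\label{lem:relations}
Let $\gamma$ and $\delta$ be transversals to the same direction.

\textup{(a)} If they are disjoint, then $T_\gamma$ and $T_\delta$ commute.

\textup{(b)} If they cross exactly once, with intersection number $\varepsilon=\gamma\cdot\delta$, then
\[
T_{\gamma+\delta}=T_\gamma^{-\varepsilon}T_\delta T_\gamma^{\varepsilon}=T_\delta^{\varepsilon}T_\gamma T_\delta^{-\varepsilon}.
\]
Consequently, any two of $T_\gamma$, $T_\delta$, $T_{\gamma+\delta}$ satisfy the braid relation $TT'T=T'TT'$, generate the same group, and are conjugate in this group.
\end{lem}

\begin{proof}
Take the direction to be vertical and $A$ to be thin. In case (a), and in case (b) with $\varepsilon=1$, we have $\nu\ge0$ along $\delta$. The real parts of the forms in \eqref{eq:path} are $\xi+ta\nu$ with $0\le t\le1$. So $\delta$ is a transversal for all of them, and by (T1) its twist is constant along the path. The map $\tau$ identifies $(\tau^*\omega,\delta)$ with $(\omega,\tau(\delta))$. Hence (T2) gives
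\[
T_\delta=T_\gamma\,T_{\tau(\delta)}\,T_\gamma^{-1}.
\]
In case (a) we have $\tau(\delta)=\delta$. In case (b) the curve $\tau(\delta)$ is isotopic to $\gamma+\delta$ through transversals.

If $\varepsilon=-1$, then $\nu\le0$ along $\delta$. We use the same path with $\tau^{-1}$ in place of $\tau$. It is the pullback of the reversed path by $\tau^{-1}$, and so defines $T_\gamma^{-1}$.

This proves the first equality in (b). The second one follows by exchanging $\gamma$ and $\delta$, and together they give the braid relation for $T_\gamma$ and $T_\delta$. The remaining assertions hold for the corresponding three elements of the braid group $B_3$.
\end{proof}

\section{The twist subgroup}\label{sec:subgroup}

\subsection{Chords}
A direction on $(S,\omega)$ is called \emph{minimal} if it contains no saddle connection. All but countably many directions are minimal. In a minimal direction every half-leaf that does not end at a zero is dense. In this subsection the vertical direction is assumed to be minimal, and ``transversal'' refers to it.

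\begin{defi}
Let $I\subset S\setminus Z$ be a compact embedded arc transverse to the vertical direction. A \emph{chord} of $I$ is a vertical segment $\ell\subset S\setminus Z$ whose ends $p,q$ are interior points of $I$, and whose interior does not meet the subarc $[p,q]\subset I$. A chord is a \emph{first return} if its interior does not meet $I$ at all.
\end{defi}

The union $\ell\cup[p,q]$ is a simple closed curve. Tilting $\ell$ inside a thin flow box turns it into a transversal $\delta(\ell)$, which is unique up to isotopy through transversals. We put $T(\ell)=T_{\delta(\ell)}$. This element does not change when $\ell$ is shifted through parallel chords. Let $N(I)\subset\Gamma$ be the group generated by $T(\ell)$ for all chords $\ell$ of $I$. Clearly, $N(J)\subset N(I)$ for $J\subset I$.

\begin{lem}\label{lem:theta}
Let $\gamma$ be a closed transversal, and let $\ell$ be a vertical segment that meets $\gamma$ exactly in its two ends. Let $\gamma_1,\gamma_2$ be the transversals obtained by closing up $\ell$ with the two arcs of $\gamma$. Then any two of $T_\gamma,T_{\gamma_1},T_{\gamma_2}$ satisfy the braid relation, generate the same group, and are conjugate in it.
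\end{lem}

\begin{proof}
The curves $\gamma_1$ and $\gamma_2$ run along $\ell$ in opposite senses. After tilting, they are the two diagonals of a thin flow box around $\ell$, and they are disjoint elsewhere. So they cross once. The curve $\gamma_1+\gamma_2$ is $\gamma$ with two fingers pushed into the box, and these can be retracted through transversals. Now apply Lemma \ref{lem:relations}(b).
\end{proof}

\begin{lem}\label{lem:split}
Let $\ell$ be a chord of $I$.

\textup{(a)} Suppose that a point $r\in I$ divides $\ell$ into two chords $\ell_1$ and $\ell_2$. Then any two of $T(\ell),T(\ell_1),T(\ell_2)$ generate the same group and are conjugate in it.

\textup{(b)} $T(\ell)$ lies in the group generated by the twists of the first returns to $I$, and is conjugate in this group to one of them.
\end{lem}

\begin{proof}
(a) The point $r$ is not in $[p,q]$. We may name the ends so that $q$ lies between $p$ and $r$, the chord $\ell_1$ joins $p$ to $r$, and $\ell_2$ joins $r$ to $q$. Shift $\ell_1$ slightly, so that the arc closing it up contains $r$ in its interior, and let $\gamma$ be the resulting transversal. Since $\ell$ and $\ell_2$ are chords, $\ell_2$ meets $\gamma$ only in its ends. Closing up $\ell_2$ with the two arcs of $\gamma$ gives $\delta(\ell_2)$ and a curve isotopic to $\delta(\ell)$ through transversals. So Lemma \ref{lem:theta} applies.

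(b) After a small shift, $\ell$ avoids the ends of $I$. If $\ell$ is not a first return, choose a side of $[p,q]$ on which $\ell$ meets $I$. Let $r$ be the point of $\ell\cap I$ on this side nearest to $[p,q]$. Then $r$ divides $\ell$ into two chords, each of which meets $I$ fewer times than $\ell$ does. Apply (a) and induction.
\end{proof}

\begin{prop}\label{prop:interval}
For every arc $I$ as above, $N(I)$ is the group generated by the twists along all closed transversals. All these twists are conjugate in $N(I)$.
\end{prop}

\begin{proof}
Call $I$ \emph{generic} if its ends lie on two distinct leaves that are not separatrices. Suppose first that $I$ is generic. The first return map to $I$ is an interval exchange. It satisfies Keane's condition, since no vertical segment joins two points that are zeros or ends of $I$. Rauzy induction therefore gives arcs $I=I_0\supset I_1\supset\cdots$ with a common left end and with lengths tending to zero; see \cite{Vi}.

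The first returns to $I_k$ form finitely many families of parallel chords. Two of these families are the winner and the loser of the next step of the induction. Each family except the loser contains a chord of $I_{k+1}$. A chord from the loser can be concatenated with one from the winner to give a first return to $I_{k+1}$. By Lemma \ref{lem:split}(a), the twist of the loser lies in $N(I_{k+1})$ as well. By Lemma \ref{lem:split}(b) we get $N(I_k)=N(I_{k+1})$. Thus $N(I)=N(I_k)$ for all $k$.

Let $J$ be any transverse arc. The leaf through the left end of $I$ meets the interior of $J$. So for large $k$ the vertical flow carries $I_k$ onto a subarc $J'\subset J$ through an embedded flow box. Sliding the arc across this box takes the chords of $I_k$ to the chords of $J'$, and moves the curves $\delta(\ell)$ through transversals. Hence
\[
N(I)=N(I_k)=N(J')\subset N(J).
\]
Every arc is contained in a generic one. It follows that $N(J)$ is the same for all $J$.

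This group is generated by twists along closed transversals. Conversely, let $\gamma$ be a closed transversal. The curves $\gamma_1,\gamma_2$ of Lemma \ref{lem:theta} come from chords of suitable subarcs of $\gamma$. So $T_\gamma\in N(I)$.

Next, let $\ell$ be a chord of a subarc of $\gamma$. Enlarge the subarc so that its interior contains $\ell\cap\gamma$. The proof of Lemma \ref{lem:split}(b) then divides $\ell$ into first returns to $\gamma$. By Lemma \ref{lem:theta}, $T(\ell)$ is conjugate to $T_\gamma$. For two closed transversals, a short subarc of the first slides onto a subarc of the second, and these arcs have the same chord twists. So all the twists are conjugate.
\end{proof}

\subsection{Generators}
Let $\alpha$ be the core curve of a cylinder on the surface over $x\in\tH$. Fix a minimal direction; it is transverse to $\alpha$. The flow in this direction has $d=2g-2+n$ incoming separatrices. Followed backwards, they divide $\alpha$ into $d$ arcs. For each arc choose a segment $\ell_j$ of the flow that starts on it and ends at the first return to $\alpha$. Close up $\ell_j$ by following the oriented curve $\alpha$ from the end of $\ell_j$ to its beginning. This gives monotone curves $\delta_1,\dots,\delta_d$. Put
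\[
T_0=T_\alpha,\qquad T_j=T_{\delta_j}\quad(1\le j\le d).
\]

\begin{thm}\label{thm:system}
In this notation the following hold.

\textup{(a)} The elements $T_0,\dots,T_d$ generate $N$. The twist along any monotone curve, over any point of $\tH$, is conjugate to $T_0$ in $N$.

\textup{(b)} The classes of $\alpha,\delta_1,\dots,\delta_d$ generate $H_1(S;\Z)$, and $\alpha\cdot\delta_j=\pm1$.

\textup{(c)} $T_0T_jT_0=T_jT_0T_j$ for $1\le j\le d$.

\textup{(d)} For distinct $i,j\ge1$ there is an integer $k_{ij}$ such that $T_i$ commutes with $T_0^{k_{ij}}T_jT_0^{-k_{ij}}$.
\end{thm}

Conjugates of cylinder twists are cylinder twists by (T2), and $d+1=2g+n-1$. So Theorem \ref{thm:gen} follows from (a).

\begin{proof}
(a) For a minimal direction $\vartheta$ over $x$, let $N(x,\vartheta)$ be the group of Proposition \ref{prop:interval}. As in the last paragraph of its proof, the twist of a chord of a subarc of $\alpha$ lies in the group generated by the twists of first returns to $\alpha$, closed up in either way. By Lemma \ref{lem:theta} this gives
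\[
N(x,\vartheta)=\langle T_0,\dots,T_d\rangle .
\]
It remains to show that $N(x,\vartheta)$ does not depend on $(x,\vartheta)$.

Take $\vartheta$ vertical, and let $I$ be a very short horizontal segment. Above $I$ there is an embedded rectangle of width $|I|$ and of much larger height. A first return to $I$ crosses this rectangle once, and can be closed up by a nearly vertical segment inside it. Hence $N(x,\vartheta)$ is generated by twists along \emph{narrow} curves, whose tangent directions are as close to $\vartheta$ as we please.

Sufficiently narrow curves are transversals to any other given direction $\vartheta'$. So $N(x,\vartheta)\subset N(x,\vartheta')$ for minimal $\vartheta'$. Thus the group depends only on $x$, and we denote it by $N(x)$. Every monotone curve over $x$ is a transversal to an open set of directions, hence to a minimal one. So its twist lies in $N(x)$.

Let $x'$ be given by $\omega+\theta$, where $|\theta|<|\omega|/10$ pointwise. A curve that is sufficiently narrow for $\omega$, or for $\omega+\theta$, is monotone for all the forms $\omega+t\theta$ with $0\le t\le1$. By (T1), $N(x)=N(x')$. Since $\tH$ is connected, $N(x)$ is independent of $x$, and contains all twists along monotone curves.

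Proposition \ref{prop:interval} gives a single conjugacy class of twists for each $(x,\vartheta)$. The narrow curves show in the same way that this class does not depend on $(x,\vartheta)$. It contains the cylinder twists, and so $N(x)=N$.

(b) The complement of the graph $\alpha\cup\ell_1\cup\dots\cup\ell_d$ is a union of discs, one around each zero. So the graph carries $H_1(S;\Z)$. Each $\delta_j$ can be pushed off to cross $\alpha$ once.

(c) This is contained in Lemma \ref{lem:theta}.

(d) Suppose that $\alpha$ is horizontal and directed to the right, and that the flow goes upwards. Let $A$ be a closed flat annulus around $\alpha$. Close up $\ell_j\setminus A$ by a straight segment across $A$. The possible choices are indexed by $k\in\Z$, according to how often the segment winds around $A$. They give curves $\delta_j^{(k)}$, all transverse to the horizontal direction. We index them so that $\delta_j^{(0)}$ is isotopic to $\delta_j$ through monotone curves, and $\delta_j^{(k+1)}$ to $\alpha+\delta_j^{(k)}$.

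Here $\alpha$ and $\delta_j^{(k)}$ are transversals to a common direction close to the horizontal one. By Lemma \ref{lem:relations}(b), the twist along $\delta_j^{(k)}$ is $T_0^{-k}T_jT_0^{k}$. The complement of $\delta_i^{(0)}$ in $A$ is a parallelogram. Joining the two ends of $\ell_j\setminus A$ inside it gives a curve $\delta_j^{(k)}$ disjoint from $\delta_i^{(0)}$. Now apply Lemma \ref{lem:relations}(a).
\end{proof}

\subsection{A long chain of cylinders}
We use the following results of Kontsevich and Zorich \cite{KZ}. For $g\ge4$ the stratum $\cH(2g-2)$ has three components: the hyperelliptic one, and two others distinguished by the parity of the spin structure. The parity is the Arf invariant of a quadratic form $q$ on $H_1(S;\Z/2\Z)$ that takes the value $1$ on core curves of cylinders. Every component of genus $g$ has a component of $\cH(2g-2)$ in its closure.

\begin{lem}\label{lem:chain}
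Every component of genus $g\ge4$ contains a surface with cylinder core curves $c_1,\dots,c_{2g-2},c_\infty$ such that $c_i$ and $c_{i+1}$ cross once for $1\le i<2g-2$, while all other pairs are disjoint.
\end{lem}

\begin{proof}
Closed geodesics that avoid the zeros persist under small deformations of $(X,\omega)$. So it suffices to treat the three components of $\cH(2g-2)$.

For $j\in\{2,4,2g-2\}$ consider the tree formed by the path $c_1,\dots,c_{2g-2}$ and two more vertices $b,c_\infty$, where $b$ is joined to $c_j$ and to $c_\infty$. We apply the Thurston--Veech construction. Take a unit square for each edge and a cylinder for each vertex, horizontal or vertical according to a two-colouring of the tree. Each cylinder is made of the squares of the incident edges. The result is a translation surface. Its complement to the vertices of the squares retracts onto the union of the $2g$ core curves. The tree has a perfect matching, so the intersection form of these curves is unimodular. Hence the surface has genus $g$ and one zero, and the core curves form a basis of its homology.

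If $j=2g-2$, then each cylinder has at most two squares. Rotating all squares by $\pi$ defines an involution that acts as $-1$ on homology. So the surface is hyperelliptic.

If $j=2$ or $4$, then $c_j$ meets three other core curves. A hyperelliptic involution would reverse each core curve, because their classes are independent. It would then act on $c_j$ as a reflection with three fixed points, which is impossible. So these two surfaces are not hyperelliptic.

It remains to compare their parities. The orthogonal complement of $\langle b,c_\infty\rangle$ modulo $2$ has the basis $c_j+c_\infty$ and $c_i$ $(i\ne j)$. This basis is a chain, and $q(c_j+c_\infty)=0$. Let $q_0$ be the quadratic form on an abstract chain $e_1,\dots,e_{2g-2}$ with all $q_0(e_i)=1$. Then $q$ restricts on the complement to $q_0+\langle w_j,\cdot\rangle$, where $w_2=e_1$ and $w_4=e_1+e_3$. The Arf invariant of this form is ${\rm Arf}(q_0)+q_0(w_j)$. Since $q_0(w_2)=1$ and $q_0(w_4)=0$, the two parities differ.
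\end{proof}

\begin{nota}\label{not:braid}
Let $g\ge4$, and put $r=2g-1$. Any two closed geodesics are transversals to a common direction. So by Lemma \ref{lem:relations} there is a homomorphism
\[
\beta\colon B_r\to N,\qquad\sigma_i\mapsto T_{c_i},
\]
whose image commutes with $T_{c_\infty}$. Recall that the commutator subgroup $B_r'$ is perfect, since $r\ge5$ \cite{GL}.
\end{nota}

\begin{lem}\label{lem:cyclic}
Let $g\ge4$, and let $\rho$ be a homomorphism from $N$ to any group. If $\rho(\beta(B_r'))=1$, then all twists have the same image. In particular, this holds if $\rho(N)$ is solvable.
\end{lem}

\begin{proof}
We have $\rho(T_{c_1})=\rho(T_{c_2})$. Apply Theorem \ref{thm:system} with $\alpha=c_1$ and with a minimal direction close to that of $c_2$. One of the first returns, say $\ell_1$, can be taken inside the cylinder around $c_2$. One of the two ways of closing it up is then isotopic to $c_2$ through monotone curves. By Lemma \ref{lem:theta}, $\rho(T_1)=\rho(T_0)$.

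By Theorem \ref{thm:system}(d), each $\rho(T_i)$ now commutes with $\rho(T_0)$. By (c) these two elements also satisfy the braid relation, so they are equal. Part (a) finishes the proof.
\end{proof}

\section{Representations of the group $\pi_1^{\rm orb}(\cH)$}\label{sec:reps}

\subsection{Twists acting by square-zero perturbations}
Fix generators $T_0,\dots,T_d$ as in Theorem \ref{thm:system}, and put $H=H_1(S;\C)$.

\begin{lem}\label{lem:irred}
For every field $k$, the transvections $\rho_0(T_i)$ act irreducibly on $H_1(S;k)$.
\end{lem}

\begin{proof}
By Theorem \ref{thm:system}(b), a non-zero vector pairs non-trivially with one of the curves $\alpha,\delta_j$. So a non-zero invariant subspace contains the class of one of these curves. Since $\alpha\cdot\delta_j=\pm1$, it contains all of them.
\end{proof}

\begin{prop}\label{prop:operators}
Let $n_0,\dots,n_d$ be operators, not all zero, that act irreducibly on a finite-dimensional complex vector space $W$. Suppose that $n_i^2=0$ for all $i$, that $1+n_0$ and $1+n_j$ satisfy the braid relation for $j\ge1$, and that
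\begin{equation}\label{eq:commute}
n_i(1+k_{ij}n_0)n_j=0\qquad\text{for distinct } i,j\ge1 .
\end{equation}
Then there is an isomorphism $H\to W$ that carries $\rho_0(T_i)$ to $1+n_i$ for all $i$.
\end{prop}

\begin{proof}
By irreducibility, no non-zero vector is killed by all the $n_i$. The braid relation reads
\[
n_0+n_0n_jn_0=n_j+n_jn_0n_j .
\]
The image of this operator lies in $\im n_0\cap\im n_j$. A vector in this intersection is killed by $n_0$ and $n_j$, and by \eqref{eq:commute} also by every other $n_i$. Hence the operator is zero:
\[
n_0n_jn_0=-n_0,\qquad n_jn_0n_j=-n_j .
\]
In particular, $n_0\ne0$. Choose $0\ne u_0\in\im n_0$, and put $u_j=n_ju_0$ for $j\ge1$. Using \eqref{eq:commute} we find
\begin{equation}\label{eq:table}
n_iu_j=a_{ij}u_i,\qquad\text{where}\quad a_{ii}=0,\ \ a_{j0}=1,\ \ a_{0j}=-1,\ \ a_{ij}=k_{ij}
\end{equation}
for distinct $i,j\ge1$.

Two commuting symplectic transvections $1+n$ and $1+n'$ satisfy $nn'=0$. So by Theorem \ref{thm:system} and Lemma \ref{lem:irred}, the operators $\rho_0(T_i)-1$ on $H$ satisfy the hypotheses of the proposition. For them we may take $e_0=[\alpha]$ and $e_j=\pm[\delta_j]$ as the vectors in \eqref{eq:table}. These vectors are non-zero and span $H$.

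If $\sum\lambda_je_j=0$, then $\sum_ja_{ij}\lambda_j=0$ for all $i$. So $\sum\lambda_ju_j$ is killed by all the $n_i$, and is zero. Therefore $e_j\mapsto u_j$ defines a non-zero linear map $H\to W$. It intertwines the operators by \eqref{eq:table}, and it is bijective because both spaces are irreducible.
\end{proof}

\subsection{Symplectic representations of small degree}
We need the following result.

\medskip\noindent{\bf Formanek's Theorem} (\cite[Theorem 23]{Fo}). {\em Let $r\ge7$, and let $W$ be an irreducible complex representation of $B_r$ with $2\le\dim W\le r-1$. Then, for some $y,z\in\C^*$, $W$ is the tensor product of the character $\sigma_i\mapsto y$ with the non-trivial composition factor of the reduced Burau representation at the parameter $z$. Its dimension is $r-2$ if $1+z+\dots+z^{r-1}=0$, and $r-1$ otherwise.}
\medskip

On such a representation $\sigma_1$ has the eigenvalue $-yz$ once, and all its other eigenvalues equal $y$. For $z=1$ the Burau representation is the reflection representation of the symmetric group. For $z=-1$ the generators act in it by non-trivial transvections.

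\begin{lem}\label{lem:transvection}
Let $g\ge4$, let $V$ be a complex symplectic space of dimension at most $2g$, and let $\rho\colon N\to\Sp(V)$ be a homomorphism under which the twists do not all have the same image. Then there is $c\in\{\pm1\}$ such that $c\rho(T)$ is a transvection for every twist $T$.
\end{lem}

\begin{proof}
Let $B_r$ act on $V$ via $\rho\circ\beta$, and put $t=\rho(T_{c_\infty})$. This operator commutes with $B_r$ and is conjugate to the image of $\sigma_1$. It is not a scalar, because all twists are conjugate and their images are not all equal.

By Lemma \ref{lem:cyclic}, the perfect group $B_r'$ acts non-trivially. So $B_r$ has a composition factor $W$ with $\dim W\ge2$. By Formanek's Theorem, $\dim W\ge r-2=2g-3$. The factor $W$ occurs in a generalized eigenspace of $t$, with eigenvalue $c$, say. The powers of $t-c$ embed the quotients $\ker(t-c)^{k+1}/\ker(t-c)^k$ equivariantly in $\ker(t-c)$. So $W$ occurs in $\ker(t-c)$.

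The eigenspaces of $t$ for $c$ and $c^{-1}$ have the same dimension, and
\begin{equation}\label{eq:half}
2\dim W\ge4g-6>2g\ge\dim V .
\end{equation}
Hence $c=\pm1$. If $\rank(t-c)=1$, then $ct$ is a transvection, and we are done by conjugacy.

Suppose that $\rank(t-c)\ge2$. Then $\dim W\le2g-2=r-1$, so $W$ is as in Formanek's Theorem. Its dual is also a composition factor of $V$, and so $W\cong W^*$ by \eqref{eq:half}. The eigenvalues of $\sigma_1$ on $W$ are therefore invariant under inversion. This gives $y=\pm1$ and $z=\pm1$. As $r$ is odd, $\dim W=r-1=2g-2$.

It follows that $\dim V=2g$ and that $\ker(t-c)\cong W$; we identify these two spaces. This subspace is irreducible and too large to be isotropic, so it is symplectic. That excludes $z=1$, for which $W$ is orthogonal. Thus $z=-1$, and $\sigma_1$ acts on $W$ as $y$ times a non-trivial transvection.

We have $V=W\oplus W^\perp$ with $\dim W^\perp=2$. The operator $t$ equals $c$ on $W$ and does not have the eigenvalue $c$ on $W^\perp$. Since $\sigma_1$ has the eigenvalue $y$ with multiplicity greater than $2$, we get $y=c$. But $\sigma_1$ has a non-trivial Jordan block for this eigenvalue, and $t$ has none. This is a contradiction.
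\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:rep}]
Suppose that the twists do not all have the same image, and let $c$ be as in Lemma \ref{lem:transvection}. Put $n_i=c\rho(T_i)-1$. By Theorem \ref{thm:system}(c),(d), these operators satisfy the relations of Proposition \ref{prop:operators}.

They do not vanish on all composition factors of $\C^{2h}$. Otherwise $\rho(N)$ would be solvable, contrary to Lemma \ref{lem:cyclic}. By Proposition \ref{prop:operators}, one of the composition factors is $H$. Hence $h=g$, and we may identify $\C^{2h}$ with $H$ so that $\rho(T_i)=c\rho_0(T_i)$ for all $i$. Then $\rho=\pm\rho_0$ on $N$. Since all twists are conjugate in $N$, we have $\rho(T)=c\rho_0(T)$ for every twist $T$.

Let $\varphi\in\Gamma$. Conjugation by $\varphi$ permutes the twists, so $\rho_0(\varphi)^{-1}\rho(\varphi)$ commutes with all $\rho_0(T_i)$. By Lemma \ref{lem:irred} it is a scalar $\chi(\varphi)$. The symplectic forms preserved by $\rho$ and $\rho_0$ are proportional, by the same lemma. Hence $\chi(\varphi)=\pm1$.
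\end{proof}

\section{Families of Abelian varieties over a stratum}\label{sec:abelian}

A holomorphic map $f\colon\cH\to\cA_h$ is the same as a principally polarized integral variation of Hodge structure $\mathbb V$ of type $\{(1,0),(0,1)\}$. Let $\mathbb H$ be the variation given by $H^1(X)$. As a local system it is isomorphic to $\rho_0$, by Poincar\'e duality. The orbifold $\cH$ has a finite unramified covering that is a smooth quasi-projective variety. So the following standard facts apply.

\begin{enumerate}
\item[(H1)] The monodromy of a polarized variation is semisimple, and its isotypic components are subvariations \cite[1.12--1.13]{De}.
\item[(H2)] The flat global sections of a polarized variation form a Hodge substructure \cite[7.22]{Sch}.
\item[(H3)] The monodromy of $\mathbb V$ around the puncture of a disc is quasi-unipotent. If it has finite order, then $f$ extends over the puncture. If it is unipotent and equal to $1+n$, then $n^2=0$, and the real quadratic form $u\mapsto\langle u,nu\rangle$ is semidefinite with null space $\ker n$ \cite{Sch}.
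\end{enumerate}

\begin{lem}\label{lem:period}
Let $\mathbb V$ be as above, and suppose that its complex monodromy representation is equivalent to $\chi\otimes\rho_0$ for a character $\chi\colon\Gamma\to\{\pm1\}$. Then $f$ is the period map.
\end{lem}

\begin{proof}
Tensoring $\mathbb V$ with $\chi$ does not change $f$, so let $\chi=1$. The space of flat homomorphisms $\mathbb H_\Q\to\mathbb V_\Q$ is one-dimensional. By (H2) it has type $(0,0)$, and so $\mathbb H_\Q\cong\mathbb V_\Q$ as variations.

By Lemma \ref{lem:irred}, the monodromy acts irreducibly on $\mathbb H_\Z/p$ for every prime $p$. Hence every invariant lattice in $\mathbb H_\Q$ is a multiple of $\mathbb H_\Z$, and we may take the isomorphism to be integral. The two polarizations are proportional. Being positive and unimodular, they coincide.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:abelian}]
(a) Apply Theorem \ref{thm:rep} to the monodromy $\rho$ of $\mathbb V$. In its second case Lemma \ref{lem:period} applies. In its first case the common image $\tau$ of the twists is central in $\rho(\Gamma)$. By (H3) some power of $\tau$ is unipotent. A central unipotent element acts trivially in a semisimple representation. So $\tau$ has finite order by (H1), and $f$ extends by (H3).

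(b) All twists are conjugate to a cylinder twist. So (H3) applies to $n_T=\rho(T)-1$ for every twist $T$. The operators $n_T$ are skew-adjoint. If two twists $T,T'$ commute, then for a real vector $u$ we have
\[
\langle n_Tu,\,n_{T'}n_Tu\rangle=-\langle u,\,n_{T'}n_T^2u\rangle=0 ,
\]
and hence $n_{T'}n_T=0$. By Theorem \ref{thm:system}, the operators $\rho(T_i)-1$ thus satisfy the relations of Proposition \ref{prop:operators}.

The normal subgroup $N$ acts semisimply, by (H1) and Clifford's theorem. By Proposition \ref{prop:operators}, each of its irreducible constituents is trivial or standard. Therefore
\[
\mathbb V_\Q=\mathbb V_\Q^{\,N}\oplus(\mathbb H_\Q\otimes\mathbb U),\qquad\text{where}\quad\mathbb U=\Hom(\mathbb H_\Q,\mathbb V_\Q)^N .
\]
In a semisimple $\Gamma$-module the $N$-invariants form a sum of isotypic components. So by (H1) this is a decomposition of variations.

The variation $\mathbb U$ has weight $0$. A component of $\mathbb U$ of type $(p,-p)$ with $p>0$ would give a component of $\mathbb V$ of type $(p+1,-p)$. Hence $\mathbb U$ has type $(0,0)$. Its monodromy preserves a lattice and a definite form, and so is finite. Over a finite unramified covering of $\cH$ we obtain $\mathbb V_\Q\cong\mathbb V_\Q^{\,N}\oplus\mathbb H_\Q^{\,k}$, as required.
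\end{proof}

\section{Holomorphic maps between strata}\label{sec:strata}

Let $\cH'$ be a component of genus $h\le g$ whose differentials have $m$ zeros. Marking the zeros defines a finite map from $\PH'$ to the moduli space $\cM_{h,m}$ of curves with $m$ unordered marked points. Let $\Mod_{h,m}$ be the corresponding mapping class group.

Teichm\"uller space is a bounded domain. So any holomorphic map $\cH\to\PH'$ is constant on the $\C^*$-orbits. We therefore fix a non-constant holomorphic map $F\colon\cH\to\PH'$, and write
\[
F(X,\omega)=(X',[\omega']).
\]
Let $\rho'\colon\Gamma\to\Mod_{h,m}$ be its monodromy, and $\rho\colon\Gamma\to\Sp(2h,\Z)$ the action on $H_1(X')$. We assume that $g\ge4$.

We use two classical facts on holomorphic families of marked Riemann surfaces.

\begin{enumerate}
\item[(F1)] Over a punctured disc, some power of the monodromy is a multitwist. If the monodromy has finite order, then the map to $\cM_{h,m}$ extends over the puncture \cite{Im}.
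\item[(F2)] Over a smooth algebraic curve, a family whose monodromy preserves a non-empty essential multicurve is isotrivial \cite{Sh,Mc}.
\end{enumerate}

\subsection{The Abelian case}

\begin{prop}\label{prop:abelian}
If $\rho$ is Abelian, then alternative \textup{(ii)} of Theorem \textup{\ref{thm:tame}} holds.
\end{prop}

\begin{proof}
Consider the perfect group $P=\rho'(\beta(B_r'))$. It acts trivially on $H_1(X')$. Since $m\le2g-2<r$, every homomorphism from $B_r$ to the symmetric group on $m$ letters has cyclic image \cite[Theorem A]{Lin}. So $P$ fixes the marked points.

The image of $P$ in the Torelli group of the closed surface is trivial, because that group is residually nilpotent \cite{BL}. By the Birman exact sequence, $P$ then lies in an iterated extension of free groups and a surface group. These groups are residually nilpotent too, and so $P=1$. By Lemma \ref{lem:cyclic}, all twists have the same image $\tau\in\Mod_{h,m}$. This element is central in $\rho'(\Gamma)$.

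Suppose that $\tau$ has infinite order. By (F1), applied to a pinching disc, some power of $\tau$ is a non-trivial multitwist. Its curves are preserved by $\rho'(\Gamma)$. By (F2), $F$ is constant on every irreducible algebraic curve in $\cH$, and hence is constant. This contradicts our assumption.

So $\rho'(N)=\langle\tau\rangle$ is finite. A power of the loop around a cusp of a Teichm\"uller curve is a product of twists in parallel cylinders. Since $\PH'\to\cM_{h,m}$ is finite, (F1) shows that $F$ extends over these cusps and over the punctures of the pinching discs.

If $\PH'$ contained no complete curve, then $F$ would be constant on every Teichm\"uller curve. The surfaces with rational periods are dense in $\cH$ and generate Teichm\"uller curves. By continuity, $F$ would be constant on every $\GL_2^+(\R)$-orbit. By the ergodicity theorem of Masur and Veech there is a dense orbit (see \cite{Zo}), so $F$ would be constant.
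\end{proof}

\subsection{The non-Abelian case}
A point $p\in X\setminus Z$ is called \emph{periodic} if the $\GL_2^+(\R)$-orbit closures of $(X,\omega,p)$ and of $(X,\omega)$ have the same dimension.

\medskip\noindent{\bf Apisa's Theorem} (\cite{Ap}). {\em Let $(X,\omega)$ have a dense orbit in a component $\cH$ of genus at least $2$. If $p$ is a periodic point, then $\cH$ is hyperelliptic and $p$ is a Weierstrass point.}
\medskip

\begin{prop}\label{prop:nonabelian}
If $\rho$ is not Abelian, then $\cH'=\cH$ and $F(X,\omega)=(X,[\omega])$.
\end{prop}

\begin{proof}
By Theorem \ref{thm:rep} and Lemma \ref{lem:period}, we have $h=g$ and ${\rm Jac}\,X'\cong{\rm Jac}\,X$ at every point. By the Torelli theorem, $X'\cong X$.

The two families of curves over $\tH$ give two holomorphic maps to the Teichm\"uller space $\mathcal T_g$. They have the same projection to $\cM_g$, and the mapping class group is countable. So by Baire's theorem they differ by a single mapping class. We use it to identify the two families over $\tH$. Let $D$ and $D'$ be the divisors of $\omega$ and $\omega'$ on this family.

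The divisor $D'$ is $\Gamma$-invariant. Indeed, the two actions of $\Gamma$ on the family differ by elements of its automorphism group. This group is finite and is normalized by $\Gamma$, so it commutes with some powers of the $T_i$. By Lemma \ref{lem:irred} it acts on homology by $\pm1$. Hence it is trivial or generated by a hyperelliptic involution, and such an involution preserves every effective canonical divisor.

The points of $D'$ are holomorphic sections of the family over $\tH$. We claim that they are carried along by the affine maps between the surfaces of a $\GL_2^+(\R)$-orbit. The argument is that of \cite{Ap}. A Teichm\"uller disc is isometrically embedded in $\mathcal T_g$, and a section lifts it holomorphically to $\mathcal T_{g,1}$. Holomorphic maps do not increase the Kobayashi distance, which is the Teichm\"uller distance. So the lift is isometric too. Thus the extremal map between two of the marked surfaces has the same dilatation as the affine map. By Teichm\"uller's uniqueness theorem the two maps coincide, which proves the claim.

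Consequently, the triples $(X,\omega,p)$ with $p\in D'\setminus Z$ form a closed invariant set with finite fibres over $\cH$. Let $(X,\omega)$ have a dense orbit. By Apisa's Theorem, a point of $D'\setminus Z$ can only be a Weierstrass point, and only if $\cH$ is hyperelliptic. In that case $\Gamma$ permutes transitively the Weierstrass points outside $Z$. There are at least $2g+1$ of them, while $\deg D'=2g-2$. So none of them lies in $D'$. By continuity, $D'$ is supported on $Z$ everywhere, with constant multiplicities.

Choose $b\in H_1(S,Z;\Z)$ with boundary $D'-D$. This divisor is principal. By Abel's theorem, at each point of $\tH$ the integral $\int_b\omega$ is an absolute period of $\omega$. By Baire's theorem there is a fixed class $e\in H_1(S;\Z)$ such that $\int_{b-e}\omega=0$ on a non-empty open set. The relative periods are local coordinates, so $b=e$. Hence $D'=D$, and $\omega'$ is proportional to $\omega$.
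\end{proof}

Theorem \ref{thm:tame} follows from Propositions \ref{prop:abelian} and \ref{prop:nonabelian}.

\begin{proof}[Proof of Corollary \ref{cor:aut}]
(a) A pinching disc leaves every compact subset of $\PH$. So a proper map is not constant and cannot extend over the puncture. Thus alternative (i) holds.

(b) Let $\Psi$ be an automorphism of $\cH$, and let $F\colon\cH\to\PH$ be its composition with the projection. As noted at the start of this section, $\Psi$ and $\Psi^{-1}$ send $\C^*$-orbits to $\C^*$-orbits. So $F$ induces a homeomorphism of $\PH$, and does not extend over the puncture of a pinching disc. By Propositions \ref{prop:abelian} and \ref{prop:nonabelian}, $F$ is the projection.
\end{proof}

We close with the question that our method leaves open.

\begin{prob}\label{prob}
Does the twist subgroup $N$ have finite index in $\pi_1^{\rm orb}(\cH)$ for every component $\cH$?
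\end{prob}

Whenever it does, the Abelian maps in Theorems \ref{thm:tame} and \ref{thm:abelian}(a) have finite monodromy. They then lift to bounded holomorphic maps on a quasi-projective variety, and so are constant.

\begin{thebibliography}{DHMS}

\bibitem[Ap]{Ap} P.~Apisa, \emph{$\GL_2\R$-invariant measures in marked strata: generic marked points, Earle--Kra for strata, and illumination}, Geom. Topol. 24 (2020); arXiv:1601.07894.

\bibitem[AMY]{AMY} A.~Avila, C.~Matheus, J.-C.~Yoccoz, \emph{Zorich conjecture for hyperelliptic Rauzy--Veech groups}, Math. Ann. 370 (2018).

\bibitem[BL]{BL} H.~Bass, A.~Lubotzky, \emph{Linear-central filtrations on groups}, Contemp. Math. 169 (1994), 45--98.

\bibitem[CS]{CS} A.~Calderon, N.~Salter, \emph{Framed mapping class groups and the monodromy of strata of Abelian differentials}, J. Eur. Math. Soc. 25 (2023); arXiv:2002.02472.

\bibitem[CHQY]{CHQY} D.~Chen, J.~Huang, Y.~Qiu, F.~Yu, \emph{Non-asphericity of strata of Abelian differentials: fundamental groups and Smith theory}, arXiv:2612.02401.

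\bibitem[ChS]{ChS} L.~Chen, N.~Salter, \emph{Holomorphic maps between configuration spaces of Riemann surfaces}, preprint (2023).

\bibitem[De]{De} P.~Deligne, \emph{Un th\'eor\`eme de finitude pour la monodromie}, in: Discrete groups in geometry and analysis, Progr. Math. 67, Birkh\"auser, 1987, 1--19.

\bibitem[DHMS]{DHMS} R.~De Pool, P.~Huxford, D.~Minahan, J.~Schillewaert, \emph{Rigidity of maps between configuration spaces}, arXiv:2607.05826.

\bibitem[Fa]{Fa} B.~Farb, \emph{Global rigidity of the period mapping}, arXiv:2105.13178.

\bibitem[Fo]{Fo} E.~Formanek, \emph{Braid group representations of low degree}, Proc. London Math. Soc. 73 (1996), 279--322.

\bibitem[FH]{FH} J.~Franks, M.~Handel, \emph{Triviality of some representations of ${\rm MCG}(S_g)$ in $\GL(n,\C)$, ${\rm Diff}(S^2)$ and ${\rm Homeo}(\mathbb T^2)$}, Proc. Amer. Math. Soc. 141 (2013).

\bibitem[Gi]{Gi} R.~Giannini, \emph{Monodromy kernels for strata of translation surfaces}, arXiv:2307.12901.

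\bibitem[GL]{GL} E.~A.~Gorin, V.~Ya.~Lin, \emph{Algebraic equations with continuous coefficients and some problems of the algebraic theory of braids}, Math. USSR-Sb. 7 (1969), 569--596.

\bibitem[GR]{GR} R.~Guti\'errez-Romo, \emph{Classification of Rauzy--Veech groups: proof of the Zorich conjecture}, Invent. Math. 215 (2019).

\bibitem[Ha]{Ha} U.~Hamenst\"adt, \emph{Generating the spin mapping class group by Dehn twists}, arXiv:2002.08213.

\bibitem[Im]{Im} Y.~Imayoshi, \emph{Holomorphic families of Riemann surfaces and Teichm\"uller spaces}, in: Riemann surfaces and related topics, Ann. of Math. Stud. 97, Princeton, 1981, 277--300.

\bibitem[KZ]{KZ} M.~Kontsevich, A.~Zorich, \emph{Connected components of the moduli spaces of Abelian differentials with prescribed singularities}, Invent. Math. 153 (2003), 631--678.

\bibitem[Ko]{Ko} M.~Korkmaz, \emph{The symplectic representation of the mapping class group is unique}, arXiv:1108.3241.

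\bibitem[Lin]{Lin} V.~Lin, \emph{Braids and permutations}, arXiv:math/0404528.

\bibitem[LZ]{LZ} V.~Lin, M.~Zaidenberg, \emph{Automorphism groups of configuration spaces and discriminant varieties}, arXiv preprint, May 2015.

\bibitem[LM]{LM} E.~Looijenga, G.~Mondello, \emph{The fine structure of the moduli space of abelian differentials in genus $3$}, Geom. Dedicata 169 (2014), 109--128.

\bibitem[Mc]{Mc} C.~T.~McMullen, \emph{From dynamics on surfaces to rational points on curves}, Bull. Amer. Math. Soc. 37 (2000), 119--140.

\bibitem[Mo]{Mo} N.~H.~Morris, \emph{Rigidity for families of Abelian varieties over $\cM_{g,n}$}, arXiv:2611.18959.

\bibitem[Sa]{Sa} N.~Salter, \emph{Fundamental groups of strata of abelian differentials of low codimension}, arXiv:2509.25357.

\bibitem[Sch]{Sch} W.~Schmid, \emph{Variation of Hodge structure: the singularities of the period mapping}, Invent. Math. 22 (1973), 211--319.

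\bibitem[Sh]{Sh} H.~Shiga, \emph{On monodromies of holomorphic families of Riemann surfaces and modular transformations}, Math. Proc. Cambridge Philos. Soc. 122 (1997), 541--549.

\bibitem[Vi]{Vi} M.~Viana, \emph{Ergodic theory of interval exchange maps}, Rev. Mat. Complut. 19 (2006), 7--100.

\bibitem[Zo]{Zo} A.~Zorich, \emph{Flat surfaces}, in: Frontiers in number theory, physics, and geometry I, Springer, 2006, 437--583.

\end{thebibliography}

\end{document}
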